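# LOGARITHMIC WANDERING FOR A DIRECTED MANIFOLD IN A PERIODIC RANDOM ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

*We study the ground state of a directed manifold, that is, a polymer whose time parameter ranges over $\mathbb Z^d$, in a random medium which is independent along the manifold and is homogeneous and periodic in the transverse direction. For $d=3$ and a piecewise parabolic potential of any strength, we prove that the mean square displacement at distance $r$ is of order $\log r$, as predicted by Bragg glass theory. For $d=2$ and infinite strength, we prove super-roughness with its exact amplitude: the height at the center of a box of size $N$ is asymptotically Gaussian, with variance $(\log N)^2/16\pi^2$. Both proofs rest on an exact representation of the ground state by a random spanning tree.*

**1. Introduction.** We consider the analog of a directed polymer in which time is replaced by a point $x$ of the box $\Lambda=\{-N,\dots,N\}^d$. A configuration is a function $\varphi:\mathbb Z^d\to\mathbb R$ vanishing outside $\Lambda$. Without the medium, its energy is the Dirichlet form, which for $d=1$ is the action of a discrete Brownian path.

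The medium is built from independent variables $(\omega_x)_{x\in\Lambda}$, uniform on $[0,1)$. Given a strength $\lambda\in(0,\infty]$, the *Hamiltonian* is

$$H(\varphi)=\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2+\sum_{x\in\Lambda}V_x(\varphi_x),\qquad V_x(t)=\frac\lambda2\,\mathrm{dist}(t,\omega_x+\mathbb Z)^2,\tag{1.1}$$

where the first sum runs over the edges of $\mathbb Z^d$. For $\lambda=\infty$, the potential is the constraint $\varphi_x\in\omega_x+\mathbb Z$. This case is known as the discrete Gaussian model on a disordered substrate. At fixed $N$, it is also the strong disorder limit of the Gaussian medium with transverse covariance $\cos2\pi t$. From now on $\varphi$ denotes the minimizer of $H$, which is almost surely unique.

For $d=1$ and a Gaussian medium with decaying covariance, Petermann [19] and Bezerra, Tindel and Viens [4] showed that the wandering exponent is at least $3/5$, and Méjane [17] showed that it is at most $3/4$. It was asked in [4] how the wandering depends on the spatial memory of the medium, and Lacoin [12] obtained bounds for power law memory. A periodic medium is the extreme case in which the memory never decays. It arises as soon as one considers many polymers at once. For $d=2$, the level lines of a tilted surface $\varphi$ form an array of noncrossing lines in a random medium, and $\varphi$ records their displacement. For $d=3$, the level sets form a stack of interfaces, and (1.1) is a standard model of a pinned charge density wave.

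Physicists predict that the wandering is then logarithmic. For $d=2$ the variance should grow like $(\log N)^2$, faster than without disorder. This is the *super-roughness* of Toner and DiVincenzo [22], derived from the renormalization analysis of [5]. For $d=3$ it should grow like $\log N$, at every disorder strength. This is the defining law of the *Bragg glass* of Nattermann [18], Korshunov [11] and Giamarchi and Le Doussal [10]. Ground state simulations support both predictions [16, 20, 24].

The rigorous picture is much coarser. The localization estimates of Dembin, Elboim, Hadas and Peled [8], which rely on homogeneity, independence and concentration, bound the height by $N^{(4-d)/4}$. To our knowledge, no subpolynomial upper bound was known for the ground state in a periodic medium when $d=2$ or $3$. We prove the following two results.

**THEOREM 1.1.** *Let $d=3$ and $\lambda\in(0,\infty]$. There are positive constants $c,C,h_0$, depending only on $\lambda$, such that for all $N$ and all $h\in\mathbb Z^3$ with $h_0\le|h|\le N$,*

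$$c\log|h|\le\frac1{|\Lambda|}\sum_{x\in\mathbb Z^3}\mathbf E\big[(\varphi_{x+h}-\varphi_x)^2\big]\le C\log|h|.\tag{1.2}$$

*Moreover, for $N\ge h_0$,*

$$c\log N\le\frac1{|\Lambda|}\sum_{x\in\Lambda}\mathbf E[\varphi_x^2]\le C\log N.\tag{1.3}$$

**THEOREM 1.2.** *Let $d=2$ and $\lambda=\infty$. As $N\to\infty$,*

$$\mathbf E[\varphi_0^2]=\frac{(\log N)^2}{16\pi^2}+O(\log N),$$

*and $4\pi\varphi_0/\log N$ converges in law to a standard Gaussian variable.*

Our starting point is that, over the randomness of the medium, the ground state is a linear image of a uniform point in a Voronoi cell. That this cell is a zonotope, tiled by parallelepipeds indexed by spanning trees, is classical [2, 6, 21]. Related decompositions appear in [1] and are used in [7] to compute moments of Voronoi cells. The tiling of Section 2 is a variant of Bernardi's construction [3]. We also use Wilson's algorithm [23], Fomin's identity [9] and an intersection argument of Lyons, Peres and Schramm [15]. Inequality (6.1) is a form of the relation between variance and avalanche sizes familiar to physicists [14].

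From the physical standpoint, Theorem 1.1 says that arbitrarily weak periodic disorder makes a three-dimensional manifold rough, and that arbitrarily strong disorder makes it only logarithmically so. In the normalization $\mathbf E(2\pi\varphi_x-2\pi\varphi_0)^2\approx A\log^2|x|$ used in that literature, Theorem 1.2 corresponds to the amplitude $A=1/2$.

Section 2 gives the spanning tree representation. Section 3 discusses the results and reduces Theorem 1.1 to two lemmas. Section 4 proves Theorem 1.2. Section 5 relates the tree to a random walk, and Sections 6 and 7 prove the two lemmas.

**2. Preliminaries; the Voronoi cell; spanning trees.** Functions on $\Lambda$ are extended by zero, $\langle\cdot,\cdot\rangle$ is the $\ell^2$ product, and $\Delta$ is the lattice Laplacian with zero boundary values. Constants may depend on $\lambda$, but not on $N$. Set

$$\Pi=I+\frac{\Delta}{2d},\quad\beta=2d\quad(\lambda=\infty),\qquad\qquad\Pi=\lambda(\lambda-\Delta)^{-1},\quad\beta=\lambda\quad(\lambda<\infty),$$

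and $L=I-\Pi$. In both cases $L\le-\Delta/\beta$.

If $\lambda<\infty$, write $V_x(\varphi_x)$ as a minimum over $u_x\in\omega_x+\mathbb Z$, and minimize $H$ over $\varphi$ first. This gives $\varphi=\Pi u$ and the value $\frac\lambda2\langle u,Lu\rangle$. If $\lambda=\infty$, set $u=\varphi$. In both cases,

$$u\text{ minimizes }\langle u,Lu\rangle\text{ over }\omega+\mathbb Z^\Lambda,\qquad-\Delta\varphi=\beta Lu.\tag{2.1}$$

Thus $u$ is the representative of $\omega$ in the Voronoi cell

$$\mathcal V=\{u:\ \langle n,Lu\rangle\le\tfrac12\langle n,Ln\rangle\text{ for all }n\in\mathbb Z^\Lambda\}.$$

Up to null sets, $\mathcal V$ is a fundamental domain for $\mathbb Z^\Lambda$. Hence it has volume $1$, the minimizer is almost surely unique, and $u$ *is uniformly distributed on* $\mathcal V$.

The matrix $\Pi$ is symmetric and substochastic. It defines a network on $\Lambda\cup\{\partial\}$, with conductance $\Pi(x,y)$ between $x\ne y$ and conductance $1-\sum_y\Pi(x,y)$ between $x$ and the root $\partial$. For $\lambda=\infty$, we take this to be the nearest neighbor graph with all vertices outside $\Lambda$ identified, each edge having conductance $1/2d$. Write $c_e$ for the conductances, orient the edges arbitrarily, and let $\nabla_eg$ be the increment of $g$ along $e$, with $g(\partial)=0$. Then $\langle f,Lg\rangle=\sum_ec_e\nabla_ef\,\nabla_eg$.

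For a function $\xi$ on the edges, we say that $e$ *carries* $\xi_e$ from its tail to its head. Define $D\xi\in\mathbb R^\Lambda$ and the zonotope $\mathcal Z$ by

$$\langle g,D\xi\rangle=\sum_ec_e\xi_e\nabla_eg,\qquad\mathcal Z=\{D\xi:\ |\xi_e|\le\tfrac12\text{ for all }e\}.$$

A *rule* assigns, to each spanning tree $T$, a value $\xi_e=\pm\frac12$ for every edge $e\notin T$. The *tile* of $T$ is the set of vectors $D\xi$ with these values off $T$ and with $|\xi_e|<\frac12$ on $T$.

**LEMMA 2.1.** *Suppose that the tiles of a rule are pairwise disjoint. Let $T$ be a random spanning tree, with probability proportional to $\prod_{e\in T}c_e$. Given $T$, let $(\xi_e)_{e\in T}$ be independent and uniform on $[-\frac12,\frac12]$, and let the other $\xi_e$ be given by the rule. Then $Lu$ and $D\xi$ are both uniform on $\mathcal Z$. In particular, for every $g$,*

$$\langle-\Delta g,\varphi\rangle\overset{\rm law}=\beta X(g),\qquad\text{where }X(g)=\sum_ec_e\xi_e\nabla_eg.\tag{2.2}$$

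PROOF. If $|\xi_e|\le\frac12$ and $n$ is integer valued, then $\langle n,D\xi\rangle\le\frac12\sum c_e|\nabla_en|\le\frac12\langle n,Ln\rangle$. Hence $\mathcal Z\subset L\mathcal V$. The reduced incidence matrix of a spanning tree has determinant $\pm1$, so the tile of $T$ has volume $\prod_{e\in T}c_e$. By the matrix-tree theorem, these volumes add up to $\det L$, which is the volume of $L\mathcal V$. The tiles therefore fill both $\mathcal Z$ and $L\mathcal V$ up to null sets, and (2.2) follows from (2.1). $\square$

We now construct such a rule. A *half-edge* is a pair $(v,e)$, where $v$, its base, is an endpoint of $e$. At each vertex, including $\partial$, fix a total order on the half-edges based there.

Let $F$ be a subtree containing $\partial$. A half-edge $(v,e)$ is *free* in $F$ if $v\in F$ and $e\notin F$. Its address is the list of outgoing half-edges along the path of $F$ from $\partial$ to $v$, followed by $(v,e)$. The addresses of two distinct free half-edges first differ in two half-edges with the same base. Comparing these defines a total order $\prec$ on the free half-edges.

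If $F\subset T$, each half-edge $q$ of an edge outside $F$ has an *attachment* $\alpha(q)$, which is free in $F$. It is $q$ itself if $q$ is based in $F$. Otherwise it is the half-edge through which the path of $T$ from the base of $q$ to $\partial$ enters $F$. If $q,q'$ are free in $T$ and $\alpha(q)\prec\alpha(q')$, then $q\prec q'$.

The *ordering rule* is that each edge outside $T$ carries $\frac12$ from its earlier half to its later half.

**PROPOSITION 2.2.** *The tiles of the ordering rule are pairwise disjoint.*

PROOF. Let $\xi,\xi'$ represent points in the tiles of $T\ne T'$, and let $F$ be the component of $\partial$ in $T\cap T'$. Among the free half-edges of $F$ whose edge lies in $T\cup T'$, let $p$ be the first. Say that its edge $e_0$ belongs to $T$; then $e_0\notin T'$. Let $S$ be the set of vertices attached through $p$ in $T$. Note that in either tree, every vertex outside $F$ has an attachment $\succeq p$.

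Consider an edge $e\ne e_0$ with exactly one endpoint in $S$, and let $q$ be its half based outside $S$. Then $e\notin T$, and $\alpha(q)\ne p$ in $T$. If $\alpha(q)\succ p$, then $\xi$ carries the maximal amount $\frac12$ out of $S$ along $e$. If $\alpha(q)\prec p$, then $q$ is based in $F$ and $e\notin T\cup T'$, so both $\xi$ and $\xi'$ carry $\frac12$ into $S$.

Finally, along $e_0$, the function $\xi'$ carries $\frac12$ into $S$, while $|\xi_{e_0}|<\frac12$. Summing over the edges leaving $S$ gives $\langle\mathbf 1_S,D\xi\rangle<\langle\mathbf 1_S,D\xi'\rangle$. $\square$

Except in Section 4, we use the ordering rule, with orders chosen uniformly at random at each vertex, independently of one another and of everything else. The conclusion of Lemma 2.1 holds for each choice of orders, so it still holds.

We end this section with some standard random walk facts for $d=3$; see [13]. Let $(S_n)$ be the Markov chain with kernel $\Pi$, absorbed at $\partial$, and let $P_x$ be its law. It is a simple random walk, killed on leaving $\Lambda$, and observed either at every step ($\lambda=\infty$) or after independent geometric numbers of steps ($\lambda<\infty$). Let $\pi_n$ be the law of the displacement after $n$ observations when there is no killing. With $G=L^{-1}$, we have

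$$\Pi^n(x,y)\le C(1+n)^{-3/2},\qquad G(x,y)\le\frac C{1+|x-y|},\qquad\pi_n(y)+\pi_{n+1}(y)\ge cn^{-3/2}\ \text{ if }|y|^2\le n.\tag{2.3}$$

The maximal displacement during $n$ observations exceeds $t\sqrt n$ with probability at most $Ct^{-10}$. By the inequality of Doob and the identity of Wald, the maximal displacement of the underlying walk up to a stopping time $\tau$ of the observations has mean at most $C(E\tau)^{1/2}$.

For a set $F\ni\partial$, we write $\tau_F$ for its hitting time, $G_F$ for the Green function killed on $F$, and $t_F(x)=E_x\tau_F=\sum_yG_F(x,y)$. Note that $t_{\{\partial\}}\le CN^2$.

**3. Discussion of the results; strategy of proof.** Our results concern zero temperature and the potential in (1.1). We do not treat positive temperature or general periodic potentials, and we do not address the exponent $2/3$ for a single polymer in a short range medium. For $d=2$ we need $\lambda=\infty$, because the network is not planar otherwise. For $d=3$ our bounds are averaged over the box, and we do not identify the constant.

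Here is a heuristic reading of (2.2). The edges of $T$ contribute a variance of order at most $\sum_ec_e(\nabla_eg)^2$, as for the free field. The other edges are oriented coherently across the interface between two sibling subtrees. If these subtrees have diameter $\rho$, the flux of $\nabla g$ through the interface should be of order $\rho^{d-1}|\nabla g|$, and there is about one such interface per volume $\rho^d$. Scale $\rho$ should thus contribute $\rho^{d-2}\sum_x|\nabla g(x)|^2$. For the Green function, summing over $\rho\le|x|$ gives $(\log N)^2$ when $d=2$ and $\log N$ when $d=3$. The difficulty for $d=3$ is that the interfaces are very irregular, so the bound on the flux requires cancellations.

Theorem 1.1 will follow from two lemmas, in which $d=3$.

**LEMMA 3.1.** *Suppose that $g$ vanishes outside $\Lambda$, that $|g|\le a$, and that $|g(x)-g(y)|\le b$ for all neighbors $x,y\in\mathbb Z^3$. Then $\mathbf E[X(g)^2]\le CN^3ab$.*

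Fix a smooth function $\chi:\mathbb R^3\to[0,1]$, equal to $1$ on the ball $B(0,1)$ and supported in $B(0,2)$. For a constant $K$, set $g_{r,y}(x)=r^{-1}\chi((x-y)/Kr)$.

**LEMMA 3.2.** *There are constants $K\ge2$ and $\varepsilon,c>0$ with the following property. If $1\le r\le\varepsilon|h|$ and the lattice balls $B(y,2Kr)$ and $B(y+h,2Kr)$ are contained in $\Lambda$, then $\mathbf E[X(g_{r,y+h}-g_{r,y})^2]\ge c$.*

PROOF OF THEOREM 1.1.

*Step* 1: *upper bounds.* The functions

$$f_k(x)=(N+1)^{-3/2}\prod_{i=1}^3\sin\big(k_i(x_i+N+1)\big),\qquad k_i\in\frac\pi{2N+2}\{1,\dots,2N+1\},$$

form an orthonormal basis of eigenfunctions of $-\Delta$ on $\Lambda$, with eigenvalues $\sigma_k\asymp|k|^2$. Lemma 3.1 applies to $g=f_k/\sigma_k$, with $a=CN^{-3/2}|k|^{-2}$ and $b=CN^{-3/2}|k|^{-1}$. By (2.2),

$$\mathbf E[\langle f_k,\varphi\rangle^2]\le C|k|^{-3}.\tag{3.1}$$

Summing over $k$ gives the upper bound in (1.3).

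For (1.2), split $\varphi=\varphi'+\varphi''$, where $\varphi'$ contains the modes with $|k|\le1/|h|$. Then

$$\|\varphi(\cdot+h)-\varphi\|^2\le C|h|^2\langle\varphi',-\Delta\varphi'\rangle+8\|\varphi''\|^2 .$$

By (3.1), the two terms have expectations at most $CN^3$ and $CN^3\log|h|$.

*Step* 2: *lower bounds.* Summation by parts gives $|\hat g_{r,0}(k)|\le Cr^2(1+r|k|)^{-3}$ on $[-\pi,\pi]^3$. Hence the sum of $|k|^4|\hat g_{r,0}(k)|^2$ over dyadic $r\ge1$ is bounded. By Parseval's identity, for every $f\in\ell^2(\mathbb Z^3)$,

$$\sum_{r\text{ dyadic}}\ \sum_{y\in\mathbb Z^3}\langle-\Delta g_{r,y},f\rangle^2\le C\|f\|^2,$$

where $\Delta$ acts on all of $\mathbb Z^3$. Take $f=\varphi(\cdot+h)-\varphi$, so that $\langle-\Delta g_{r,y},f\rangle=\langle-\Delta(g_{r,y+h}-g_{r,y}),\varphi\rangle$.

We may assume $\varepsilon\le1/8K$. Then, for each dyadic $r\le\varepsilon|h|$, at least $cN^3$ points $y$ satisfy the hypothesis of Lemma 3.2. This gives $\mathbf E\|f\|^2\ge cN^3\log|h|$ for large $|h|$. The lower bound in (1.3) follows by taking $|h|=N$, since $\|f\|\le2\|\varphi\|$. $\square$

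**4. Covariance computations in dimension two.** In this section we prove Theorem 1.2. Thus $d=2$, $\lambda=\infty$ and $\beta c_e=1$. Let $g$ solve $-\Delta g=\delta_0$ in $\Lambda$. By (2.2), $\varphi_0$ has the law of $\sum_e\xi_e\nabla_eg$.

*Step* 1: *a planar rule.* The dual of the network is the square grid on $\{-N-\frac12,\dots,N+\frac12\}^2$. Fix a corner $z_*$ of this grid. The duals of the edges outside $T$ form a uniform spanning tree $T^*$ of the grid. Let $z^+$ be the parent of $z$ in $T^*$, rooted at $z_*$. For an oriented dual edge $(z,w)$, let $e(z,w)$ be the oriented primal edge obtained by a counterclockwise quarter turn. Our rule is that $e(z,z^+)$ carries $\frac12$.

The tiles of this rule are disjoint. Suppose that $D\xi=D\xi'$, with $\xi,\xi'$ associated with $T,T'$. By planarity, $(\xi-\xi')_{e(z,w)}=\psi(z)-\psi(w)$ for some function $\psi$ with $\psi(z_*)=0$. Following $T^*$ toward the root gives $\psi\ge0$, and following $T'^*$ gives $\psi\le0$. So $\xi=\xi'$, and hence $T=T'$.

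Set $\theta(z,w)=\nabla_{e(z,w)}g$. Lemma 2.1 gives

$$\varphi_0\overset{\rm law}=\tfrac12\Theta+\sum_{e\in T}\xi_e\nabla_eg,\qquad\Theta=\sum_{z\ne z_*}\theta(z,z^+).\tag{4.1}$$

Given $T$, the last sum is centered, with variance at most $g(0)=O(\log N)$. Since $\mathcal V$ is symmetric, $\mathbf E\varphi_0=0$, and so $\mathbf E\Theta=0$. It remains to study $\Theta$.

*Step* 2: *a determinantal formula.* Let $\Gamma$ be the inverse of the graph Laplacian of the dual grid, with zero boundary value at $z_*$. For a function $f$ on oriented dual edges, define the matrix

$$J^f(z,z')=\sum_{w\sim z}f(z,w)\big[\Gamma(z,z')-\Gamma(w,z')\big],\qquad z,z'\ne z_*.$$

The directed matrix-tree theorem, with weights $1+f$, gives

$$\mathbf E\prod_{z\ne z_*}\big(1+f(z,z^+)\big)=\det(I+J^f).\tag{4.2}$$

Write $J=J^\theta$. Taking $f(z,w)=s_z\theta(z,w)$ and comparing coefficients, we get $\mathbf E\,\theta(z,z^+)=J(z,z)$. For $z\ne z'$, the covariance of $\theta(z,z^+)$ and $\theta(z',z'^+)$ is $-J(z,z')J(z',z)$. Therefore

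$$\mathrm{Var}\,\Theta=\sum_z\mathbf E[\theta(z,z^+)^2]-\mathrm{tr}\,J^2.\tag{4.3}$$

*Step* 3: *Green function estimates.* We use the classical estimate for the mean zero Green function $G_n$ of the discrete torus of side $n$. For a unit vector $v$ and $0<|x|_\infty\le n/2$,

$$G_n(x+v)-G_n(x)=-\frac{v\cdot x}{2\pi|x|^2}+O\big(|x|^{-2}+n^{-1}\big).$$

It is a consequence of the expansion of the potential kernel and the gradient estimate for harmonic functions [13].

By odd reflection, $g$ is an alternating sum of four translates of such a function, with $n=4N+4$. Thus

$$\theta(z,z+v)=t(z)\cdot v+O\big(|z|^{-2}+N^{-1}\big),\qquad t(z)=\pm\frac{z^\perp}{2\pi|z|^2},$$

with a fixed sign. In particular, the first sum in (4.3) is $O(\log N)$.

By even reflection, the mean zero Green function $\mathcal N$ of the dual grid is a sum of four translates of $G_n$. Moreover,

$$\Gamma(z,z')-\Gamma(w,z')=[\mathcal N(z,z')-\mathcal N(w,z')]-[\mathcal N(z,z_*)-\mathcal N(w,z_*)].$$

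It follows that, whenever $|f|\le C|\theta|$,

$$|J^f(z,z')|\le C\kappa(z,z'),\qquad\kappa(z,z')=\frac1{|z|}\Big(\frac1{1+|z-z'|}+\frac1{1+|z-z_*|}\Big).\tag{4.4}$$

For distinct $z,z'$ in the disc $B(0,N/2)$, with $r=|z-z'|$, we get more precisely

$$J(z,z')=\frac{t(z)\cdot(z-z')}{\pi r^2}+O\Big(\frac1{|z|^2r}+\frac1{|z|r^2}+\frac1{N|z|}+\frac1{Nr}\Big).\tag{4.5}$$

*Step* 4: *the variance.* By (4.4), the terms of $\mathrm{tr}\,J^2$ with $z=z'$, or with one point outside $B(0,N/2)$, contribute $O(\log N)$. Inside the disc, $|J(z',z)|\le C/(|z'|r)$. Multiplied by this bound and summed over $z,z'$, the four error terms in (4.5) give $O(1)$, $O(\log N)$, $O(1)$ and $O(\log N)$, respectively. Hence

$$-\mathrm{tr}\,J^2=\frac1{4\pi^4}\sum_{z\ne z'\in B(0,N/2)}\frac{(z^\perp\cdot z')^2}{|z|^2|z'|^2|z-z'|^4}+O(\log N).$$

Fix $z$ with $|z|\le N/4$, and write $z'=z+v$. The terms with $|v|>|z|/2$ contribute $O(|z|^{-2})$ to the inner sum. For the others, $|z'|^2=|z|^2(1+O(|v|/|z|))$. By the invariance of $\mathbb Z^2$ under a quarter turn,

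$$\sum_{0<|v|\le|z|/2}\frac{(z^\perp\cdot v)^2}{|v|^4}=\frac{|z|^2}2\sum_{0<|v|\le|z|/2}\frac1{|v|^2}=|z|^2\big(\pi\log|z|+O(1)\big).$$

So the inner sum equals $|z|^{-2}(\pi\log|z|+O(1))$. For $|z|>N/4$ it is $O(N^{-2}\log N)$. The double sum is therefore $\pi^2(\log N)^2+O(\log N)$, and

$$\mathrm{Var}\,\Theta=\frac{(\log N)^2}{4\pi^2}+O(\log N).$$

With (4.1), this proves the first assertion of Theorem 1.2.

*Step* 5: *the Gaussian limit.* Let $s=s_0/\log N$, with $s_0$ a fixed real number, and let $f=e^{is\theta}-1$. By (4.2), $\mathbf Ee^{is\Theta}=\det(I+J^f)$. Conjugating by the diagonal matrix with entries $|z|^{1/2}$ changes neither the determinant nor the traces. By (4.4), the entries of the conjugated matrix are at most $C|s|$ times

$$\frac1{|z|^{1/2}(1+|z-z'|)\,|z'|^{1/2}}+\frac1{|z|^{1/2}(1+|z-z_*|)\,|z'|^{1/2}}.$$

The first kernel has bounded operator norm, by Schur's test with the function $|z|^{-1}$, and its Hilbert–Schmidt norm is $O(\log N)$. The second has rank one and norm $O(\sqrt{\log N})$. The conjugated matrix thus has operator norm $o(1)$ and Hilbert–Schmidt norm $O(1)$. Consequently,

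$$\log\det(I+J^f)=\mathrm{tr}\,J^f-\tfrac12\mathrm{tr}\,(J^f)^2+o(1).$$

Here $\mathrm{tr}\,J^f=is\,\mathbf E\Theta+O(s^2\log N)=o(1)$. Since $|f-is\theta|\le Cs^2|\theta|$, the same Hilbert–Schmidt bound gives $\mathrm{tr}\,(J^f)^2=-s^2\,\mathrm{tr}\,J^2+o(1)$. Hence $\mathbf Ee^{is\Theta}\to\exp(-s_0^2/8\pi^2)$. The last sum in (4.1) is $o(\log N)$ in probability, so Theorem 1.2 is proved. $\square$

**5. Interaction between the tree and the random walk.** From now on $d=3$. Recall Wilson's algorithm [23]. Conditionally on containing a subtree $F\ni\partial$, the tree $T$ can be grown by choosing any vertex outside $F$, running the chain from it until it hits $F$, adding the loop erasure of this path to $F$, and repeating.

We define the *excursion measure* $\mu_F$ as follows. For each free half-edge $(v,e)$ of $F$, with weight $c_e$, cross $e$ and run the chain until it is in $F$. The mass of an excursion is the product of the transition weights along it, so $\mu_F$ is invariant under time reversal. Let $C_F(p,q)$ be the mass of the excursions that leave $F$ through $p$ and return through $q$. For a half-edge $p$, let $g(p)$ be the value of $g$ at its base.

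**PROPOSITION 5.1.** *Given that $F\subset T$, and given the orders at the vertices of $F$ and the variables $(\xi_e)_{e\in F}$, the conditional mean of $X(g)$ is*

$$M(F)=\sum_{e\in F}c_e\xi_e\nabla_eg+\frac12\sum_{p\prec q}C_F(p,q)\,\big(g(q)-g(p)\big),\tag{5.1}$$

*where $p,q$ range over the free half-edges of $F$.*

PROOF. Let $e\notin F$ have halves $e^-$, at its tail, and $e^+$, at its head. Suppose first that $\alpha(e^-)=\alpha(e^+)$. Then either $e\in T$, or $\xi_e$ is decided by the random order at a vertex outside $F$. In both cases $\xi_e$ is centered given $T$. If the attachments differ, then $e\notin T$ and their order decides $\xi_e$. Hence

$$\mathbf E[\xi_e]=\frac12\sum_{p\prec q}\Big(\mathbf P[\alpha(e^-)=p,\ \alpha(e^+)=q]-\mathbf P[\alpha(e^-)=q,\ \alpha(e^+)=p]\Big),$$

all expectations being conditional.

Let $h_p(e^\pm)$ be the probability that the chain started at the base of $e^\pm$ enters $F$ through $p$. If $e^\pm$ is based in $F$, set $h_p(e^\pm)=\mathbf 1\{e^\pm=p\}$. By Wilson's algorithm, the first probability above is the probability that a first chain exits through $p$ and that a second, independent one exits through $q$ without meeting the loop erasure of the first. Fomin's identity [9] states that the difference between this probability and the one with $p,q$ exchanged equals

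$$h_p(e^-)h_q(e^+)-h_q(e^-)h_p(e^+).$$

Multiply this determinant by $c_e$ and regard it as a flow. Since $h_p$ and $h_q$ are harmonic outside $F$, the flow has no divergence there. It leaves $F$ only through $p$ and enters only through $q$, and its strength is $C_F(p,q)$. Its sum against $\nabla_eg$ is therefore $C_F(p,q)(g(q)-g(p))$. $\square$

We also need a localized version of the argument of Lyons, Peres and Schramm [15].

**LEMMA 5.2.** *Let $F\ni\partial$, let $A\subset\Lambda\setminus F$, and let $z\in A$. Let $\gamma$ be the loop erasure of the chain started at $z$ and stopped on $F$. For a nonzero finite measure $\nu$ on $\Lambda\setminus F$, set $U(y)=\sum_x\nu(x)G_F(x,y)$ and*

$$m_1=\sum_{y\in A}G_{A^c}(z,y)U(y),\qquad m_2=2\sum_{y,y'\in A}G_F(z,y)G_F(y,y')^2\big(U(y)+U(y')\big).$$

*If $m_1>0$, then*

$$\mathbf E\sum_x\nu(x)P_x\big(S\text{ hits }\gamma\cap A\text{ before }F\big)\ge\frac{m_1^2}{4m_2}.$$

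PROOF. Let $S'$ be the chain from $z$, and let $S$ be an independent chain with initial measure $\nu$, both killed on $F$. Let $I$ be the number of pairs $(m,n)$ such that $S'_m=S_n$ and $S'[0,m]\subset A$. Then $I$ has mean $m_1$. Decomposing according to the order of two visits for each chain shows that its second moment is at most $m_2$.

For such a pair, let $(\eta_0,\dots,\eta_l)$ be the loop erasure of $S'[0,m]$. Let $j$ be the smallest index for which $\eta_j$ is visited by $S'$ at a time $\ge m$. Let $i$ be the smallest index for which $\eta_i$ is visited by $S$ at a time $\ge n$. The two futures are exchangeable, so $i\le j$ with conditional probability at least $\frac12$. The points $\eta_0,\dots,\eta_j$ belong to $\gamma\cap A$, so $S$ hits $\gamma\cap A$ when $i\le j$.

The number of pairs with $i\le j$ thus has mean at least $m_1/2$ and second moment at most $m_2$. The Cauchy–Schwarz inequality concludes the proof. $\square$

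**6. Application of the divergence theorem.** We now prove Lemma 3.2. For $S\subset\Lambda$, consider the spanning forests with two components in which $S$ is the vertex set of the component not containing $\partial$. Let $\mathsf m(S)$ be the sum of $\prod c_e$ over these forests, divided by $\det L$. For a function $g\neq0$, set $\ell_S=\langle Lg,\mathbf 1_S\rangle$.

*Step* 1: *a lower bound on the variance.* We claim that

$$\mathbf E[X(g)^2]\ge\frac1{12\langle g,Lg\rangle}\sum_S\mathsf m(S)\,\ell_S^4.\tag{6.1}$$

Each facet of $\mathcal Z$ is parallel to a hyperplane spanned by a two-component forest, so its normal is $\pm\mathbf 1_S$ for some $S$. The facet with outer normal $\mathbf 1_S/\sqrt{|S|}$ is the zonotope generated by the edges that do not cross the boundary of $S$, centered at $\frac12L\mathbf 1_S$.

The volume of a zonotope is the sum of the volumes of the parallelepipeds spanned by its bases [21]. Here the bases are the forests defining $\mathsf m(S)$. Each parallelepiped has area $\sqrt{|S|}\prod c_e$, as one sees by adding a crossing edge $e$, whose height is $c_e/\sqrt{|S|}$. The facet therefore has area $\sqrt{|S|}\,\mathsf m(S)\det L$.

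Apply the divergence theorem on $\mathcal Z$ to the vector field $f\mapsto\langle g,f\rangle^3Lg$. Its divergence is $3\langle g,Lg\rangle\langle g,f\rangle^2$. On the facet above, $\langle g,f\rangle$ is distributed as $\frac12\ell_S+Y$, with $Y$ symmetric. Thus the mean of $\ell_S\langle g,f\rangle^3$ over this facet is at least $\ell_S^4/8$. The opposite facet contributes the same amount. Dividing by the volume $\det L$ of $\mathcal Z$ gives (6.1).

*Step* 2: *an identity.* Let $v\wedge v'$ be the first common vertex of the paths of $T$ from $v$ and from $v'$ to $\partial$. Then

$$\sum_{S\ni v,v'}\mathsf m(S)\,\ell_S=\mathbf E[g(v\wedge v')].\tag{6.2}$$

Indeed, $\ell_S$ is the sum, over the edges $e$ crossing the boundary of $S$, of $c_e$ times the value of $g$ inside minus its value outside. A two-component forest together with a crossing edge is the same as a spanning tree with a marked edge. The condition $v,v'\in S$ means that the marked edge lies on the path from $v\wedge v'$ to $\partial$, and the sum along this path telescopes.

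Taking $v=v'$ and $Lg=\delta_x$ in (6.2), we also get

$$\sum_{S\ni v,x}\mathsf m(S)=G(v,x).\tag{6.3}$$

*Step* 3: *nearby branches merge quickly.* Let $B=B(y+h,r)$ and $A=B(y+h,2r)$, and take $v,v'\in B$. Apply Lemma 5.2 with $F=\{\partial\}$, $z=v$ and $\nu=\delta_{v'}$. The Green function killed outside $A$ is at least $c/r$ on $B\times B$, so $m_1\ge cr$. By (2.3), $\sum_{x'\in A}G(x,x')^2\le Cr$ for every $x$. Bounding each product $G(v,\cdot)G(v',\cdot)$ by the sum of the squares gives $m_2\le Cr^2$.

Hence the chain from $v'$ hits the part in $A$ of the branch of $v$ with probability at least some $c_0>0$, which does not depend on $K$. The probability that it leaves $B(y+h,Kr)$ and later returns to $A$ is at most $C/K$. Fix $K$ so large that this is at most $c_0/2$. By Wilson's algorithm,

$$\mathbf P\big(v\wedge v'\in B(y+h,Kr)\big)\ge c_0/2.$$

The probability that the chain from $v'$ visits $B(y,2Kr)$ is at most $CKr/|h|$. This is at most $c_0/4$ if $\varepsilon$ is small. For $g=g_{r,y+h}-g_{r,y}$, we conclude that

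$$\mathbf E[g(v\wedge v')]\ge\frac{c_0}{4r}.\tag{6.4}$$

*Step* 4: *conclusion.* Let $a_S=|S\cap B|/|B|\le1$. Averaging (6.2), (6.3) and (6.4) over $B\times B$, and using (2.3), we get

$$\sum_S\mathsf m(S)\,\ell_Sa_S^2\ge\frac cr,\qquad\sum_S\mathsf m(S)\,a_S^{8/3}\le\sum_S\mathsf m(S)\,a_S^2\le\frac Cr.$$

Hölder's inequality then gives $\sum_S\mathsf m(S)\ell_S^4\ge c/r$. Since $\langle g,Lg\rangle\le C\langle g,-\Delta g\rangle\le C/r$, Lemma 3.2 follows from (6.1). $\square$

**7. Proof of Lemma 3.1.** We reveal $T$ by Wilson's algorithm, always starting from a vertex where the expected hitting time of the current tree is largest. Let $F_0=\{\partial\}$. While $F_k$ is not spanning, let $z_k$ maximize $t_{F_k}$, let $\gamma_k$ be the set of new vertices on its branch, and let $F_{k+1}$ be $F_k$ with this branch added. Set $\rho_k=t_{F_k}(z_k)^{1/2}$. This sequence is nonincreasing and lies in $[1,CN]$.

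Along with each branch, we reveal the orders at its vertices and the variables $\xi_e$ on its edges; the order at $\partial$ is revealed at the start. Call this filtration $(\mathcal F_k)$. By Proposition 5.1, $M(F_k)$ is a martingale. It starts at $0$, since $g(\partial)=0$, and it ends at $X(g)$.

The plan is as follows. A new branch changes (5.1) mainly through the excursions that meet it. At scale $\rho$ these have mass of order $\rho$, and there are about $(N/\rho)^3$ steps at that scale. To make this precise, define

$$\mathrm{cap}_F(R)=\mu_F(w\text{ meets }R),\qquad R\subset\Lambda\setminus F.$$

In the next two propositions, $F$ is a subtree containing $\partial$ which is not spanning, and $\rho^2=\max t_F$. Their proofs are given in Sections 7.1 and 7.2.

**PROPOSITION 7.1.** *For every $z\notin F$, the range $R=\{S_n:n<\tau_F\}$ satisfies $E_z[\mathrm{cap}_F(R)^2]\le C\rho^2$.*

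**PROPOSITION 7.2.** *Let $t_F(z)=\rho^2$, and let $\gamma$ be the loop erasure of the chain from $z$ to $F$. Then*

$$\mathbf E\sum_{x\in\Lambda}\big(t_F(x)-t_{F\cup\gamma}(x)\big)\ge c\rho^5.$$

*Step* 1: *decomposition of an increment.* Fix $k$, condition on $\mathcal F_k$, and write $F,F',\gamma,\rho$ for $F_k,F_{k+1},\gamma_k,\rho_k$. Set $\vartheta=\min(a,b\rho)$. By the displacement bound of Section 2, for every $y\notin F$,

$$E_y\Big[\max_{n\le\tau_F}|g(S_n)-g(y)|\Big]\le C\vartheta.\tag{7.1}$$

Excursions of $\mu_F$ that avoid $\gamma$ contribute equally to $M(F)$ and to $M(F')$. We may therefore write $M(F')-M(F)=\delta_1+\delta_2$, as follows.

- The term $\delta_1$ collects the new tree edges in (5.1), and the pairs $p,q$ both based on $\gamma$.
- The term $\delta_2$ collects the pairs with one half-edge based in $F$ and the other on $\gamma$, minus the contribution to $M(F)$ of the excursions that meet $\gamma$.

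*Step* 2: *estimation of* $\delta_1$. Assign each new tree edge to its endpoint farther from the root. Assign each pair based on $\gamma$ to the one of its two bases that is nearer to the root. Pairs with a common base contribute zero. For the other pairs assigned to $y$, the sign is decided by the random order at $y$, and it is symmetric.

Given $\gamma$, the sums assigned to the different $y\in\gamma$ are thus independent and centered. Each is bounded by $C\vartheta$, by (7.1). Since $\mathbf E|\gamma|\le\rho^2$, we obtain $\mathbf E\delta_1^2\le C\rho^2\vartheta^2$.

*Step* 3: *estimation of* $\delta_2$. An excursion of $\mu_{F'}$ from $F$ to $\gamma$ is an excursion of $\mu_F$ stopped at its first visit to $\gamma$. Hence

$$|\delta_2|\le\int\mathbf 1\{w\text{ meets }\gamma\}\,\mathrm{osc}_w\,g\ \mu_F(dw),$$

where $\mathrm{osc}_w\,g$ is the oscillation of $g$ along $w$. This oscillation is at most the oscillation after the first visit to $\gamma$, plus the oscillation before the last visit. By time reversal, the two have the same integral.

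The Markov property at the first visit and (7.1) now give $|\delta_2|\le C\vartheta\,\mathrm{cap}_F(\gamma)$. The branch $\gamma$ is contained in the range of the chain that generates it. Proposition 7.1 and Step 2 therefore yield

$$\mathbf E\big[(M(F_{k+1})-M(F_k))^2\,\big|\,\mathcal F_k\big]\le C\rho_k^2\min(a,b\rho_k)^2.\tag{7.2}$$

*Step* 4: *finishing the proof.* Let $\rho\ge1$ be dyadic, and consider the steps with $\rho_k\in[\rho,2\rho)$. At the first of them, the nonnegative quantity $\sum_xt_{F_k}(x)$ is at most $4\rho^2|\Lambda|$. By Proposition 7.2, each of them decreases it by at least $c\rho^5$ in conditional expectation. The expected number of these steps is therefore at most $CN^3\rho^{-3}$. Summing (7.2),

$$\mathbf E[X(g)^2]\le CN^3\sum_{\rho\text{ dyadic}}\frac{\min(a,b\rho)^2}{\rho}\le CN^3ab.$$

This proves Lemma 3.1, subject to the two propositions.

7.1. *Proof of Proposition 7.1.* We first show that, for every $z\notin F$,

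$$E_z[\mathrm{cap}_F(R)]\le C\rho.\tag{7.3}$$

Let $|w|$ be the number of times at which the excursion $w$ is outside $F$. Cutting at the first and last visits to $R$, as in Step 3, gives

$$\int\mathbf 1\{w\text{ meets }R\}\,|w|\ \mu_F(dw)\le2\rho^2\,\mathrm{cap}_F(R).$$

So at least half of $\mathrm{cap}_F(R)$ comes from excursions with $|w|<4\rho^2$. To prove (7.3), it is enough to show that for every dyadic $m\ge1$,

$$E_z\big[\mu_F(w\text{ meets }R,\ m\le|w|<2m)\big]\le C\sqrt m.\tag{7.4}$$

An excursion with a marked visit to $x\notin F$ is a pair of independent chains from $x$, stopped on $F$. If the excursion is counted in (7.4), then both chains hit $F$ within $2m$ steps, and one of them meets $R$. Set $\psi(x)=P_x(\tau_F\le2m)$. Since there are at least $m$ ways to choose the mark, the mass in (7.4) is at most

$$\frac2m\sum_{x\notin F}\psi(x)\,P_x(\text{the chain visits }R\text{ by time }2m).\tag{7.5}$$

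Split $R$ into blocks of $m$ consecutive times. The block with index $i$ starts at $S_{im}$, provided that $im<\tau_F$. Consider a block that starts at $y$ and an independent chain from $x$. By the displacement bound and (2.3), the probability that the chain visits the block by time $2m$ is at most

$$C\Big(1+\frac{|x-y|}{\sqrt m}\Big)^{-10}\le C\sum_{j\text{ dyadic}}j^{-5}(jm)^{3/2}\,(\pi_{jm}+\pi_{jm+1})(x-y).$$

By the Markov property, $\sum_{x\notin F}\pi_n(x-y)\psi(x)\le P_y(\tau_F\le n+2m)$. The expectation of (7.5) is therefore at most

$$\frac Cm\sum_{j\text{ dyadic}}j^{-5}(jm)^{3/2}\sum_{i\ge0}P_z\big(im<\tau_F\le(i+j+3)m\big).$$

The inner sum is at most $j+3$, since no value of $\tau_F$ lies in more than $j+3$ of these intervals. This proves (7.4), and hence (7.3).

For the second moment, let $A_n=\mathrm{cap}_F(\{S_i:i\le n,\ i<\tau_F\})$ and $A_{-1}=0$. By subadditivity of $\mathrm{cap}_F$ and (7.3),

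$$E_z[A_\infty-A_{n-1}\mid S_0,\dots,S_n]\le C\rho.$$

Since $A_\infty^2\le2\sum_n(A_n-A_{n-1})(A_\infty-A_{n-1})$, we get $E_zA_\infty^2\le2C\rho\,E_zA_\infty\le C'\rho^2$. $\square$

7.2. *Proof of Proposition 7.2.* Let $A=\{y:t_F(y)>\rho^2/4\}$. By the strong Markov property,

$$t_F(x)-t_{F\cup\gamma}(x)\ge\frac{\rho^2}4\,P_x\big(S\text{ hits }\gamma\cap A\text{ before }F\big).\tag{7.11}$$

We apply Lemma 5.2 with $\nu$ the counting measure on $\Lambda\setminus F$, so that $U=t_F\le\rho^2$.

Stopping the chain when it leaves $A$ gives $\rho^2=t_F(z)\le t_{A^c}(z)+\rho^2/4$. Hence

$$m_1\ge\frac{\rho^2}4\,t_{A^c}(z)\ge\frac3{16}\rho^4.$$

Next, Markov's inequality and iteration give $P_y(\tau_F>n)\le Ce^{-cn/\rho^2}$ for all $y$. Together with the symmetry of $\Pi$ and (2.3), this shows that

$$\sum_{y'}G_F(y,y')^2=\sum_{n\ge0}(n+1)P_y(S_n=y,\ n<\tau_F)\le C\sum_{n\ge0}(n+1)^{-1/2}e^{-cn/\rho^2}\le C\rho.$$

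Thus $m_2\le4\rho^2\cdot t_F(z)\cdot C\rho\le C\rho^5$. By Lemma 5.2, the hitting probabilities of $\gamma\cap A$ have an expected sum over $x$ of at least $c\rho^3$. Multiplying by $\rho^2/4$ proves the proposition, and completes the proof of Theorem 1.1. $\square$
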